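\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{conj}{Conjecture}
\newtheorem{theorem}[conj]{Theorem}
\newtheorem{lem}[conj]{Lemma}
\newtheorem{cor}[conj]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{keylem}{Key Lemma}
\theoremstyle{definition}
\newtheorem{defi}[conj]{Definition}
\newtheorem{question}[conj]{Question}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}

\title{Rapid Mixing of List Colourings\\ with Lists of Size $\deg(v)+o(\deg(v))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
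\maketitle

\begin{abstract}
\noindent
Cambie, Cames van Batenburg, Cranston, van den Heuvel, and Kang conjectured that the Glauber dynamics on the proper $L$-colourings of a graph mixes rapidly whenever $|L(v)|\ge\deg(v)+2$ for every vertex $v$. This is the local form of Jerrum's $\Delta+2$ conjecture. We prove it asymptotically, for all graphs: there is a function $\varphi(d)=o(d)$ such that lists of size $\deg(v)+\varphi(\deg(v))$ suffice. With lists of size $(1+\varepsilon)\deg(v)+O_\varepsilon(1)$, the relaxation time is linear in the number of vertices. Each list is compared only with the degree of its own vertex, and the degrees of adjacent vertices may differ arbitrarily.
\end{abstract}

\section{Introduction}

Suppose that every vertex $v$ of a graph $G$ holds a list $L(v)$ of at least $\deg(v)+2$ colours. Then any proper colouring from these lists can be turned into any other by changing one vertex at a time. How long does it take to reach a typical colouring if the changes are made at random? We show that the time is polynomial on every graph, once the excess $2$ is replaced by a quantity of smaller order than $\deg(v)$.

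We first fix some terms. Throughout, $G=(V,E)$ has $n$ vertices and maximum degree $\Delta$, and all colourings are proper. In one step of the \emph{Glauber dynamics}, we pick $v\in V$ and then $c\in L(v)$ uniformly at random, and give $v$ the colour $c$ unless a neighbour has it. The \emph{relaxation time} is the reciprocal of the spectral gap of this chain. The chain has no negative eigenvalues, so its mixing time exceeds its relaxation time by a factor of at most $O(1+\sum_v\log|L(v)|)$; see~\cite[Chapter 12]{LP}. Our starting point is the following.

\begin{conj}[Cambie, Cames van Batenburg, Cranston, van den Heuvel, and Kang \cite{source}]\label{conj:local}
For every graph and every list-assignment with $|L(v)|\ge\deg(v)+2$ at all vertices $v$, the Glauber dynamics mixes rapidly.
\end{conj}

\begin{mainthm}
There is a non-decreasing function $\varphi$ with $\varphi(d)=o(d)$, and for each $\varepsilon>0$ there is a constant $K_\varepsilon^*$, such that the following hold for every graph $G$ and list-assignment $L$.
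\begin{enumerate}
\item If $|L(v)|\ge\deg(v)+\varphi(\deg(v))$ for all $v$, then the Glauber dynamics has relaxation time $O(n\log(\Delta+2))$.
\item If $|L(v)|\ge(1+\varepsilon)\deg(v)+K_\varepsilon^*$ for all $v$, then it has relaxation time $O_\varepsilon(n)$.
\end{enumerate}
\end{mainthm}

We make a few comments before turning to earlier work. The coefficient $1$ in front of $\deg(v)$ is best possible, since with lists of size $\deg(v)+1$ there can be colourings from which no move is possible. The hypotheses survive fixing the colours of some vertices and deleting those colours from their neighbours' lists. So the usual self-reduction~\cite{JVV} gives a fully polynomial randomised approximation scheme for the number of $L$-colourings. We do not prove Conjecture~\ref{conj:local} itself, and our ratio $\varphi(d)/d$ tends to $0$ very slowly.

\medskip
Most earlier work concerns the case that all lists equal $\{1,\ldots,q\}$, where Conjecture~\ref{conj:local} becomes the $\Delta+2$ conjecture going back to Jerrum~\cite{Jerrum}. Rapid mixing was proved for $q>2\Delta$ by Jerrum and by Salas and Sokal~\cite{SS}, and for $q>\frac{11}6\Delta$ by Vigoda~\cite{Vigoda}. The constant was lowered slightly in~\cite{CDMPP}. For large $\Delta$ it was then lowered to $1.809$ by Carlson and Vigoda~\cite{CV}, and to $1.7408$ by Li and Oveis Gharan~\cite{LO}. The closest predecessor of our work is the following.

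\begin{theorem}[Yang \cite{Yang}]\label{thm:yang}
For every $\varepsilon>0$, if $\Delta$ is large enough and $q\ge(1+1/e+\varepsilon)\Delta$, then the Glauber dynamics on $q$-colourings has relaxation time $O_\varepsilon(n)$.
\end{theorem}

The constant $1$ has been reached under structural assumptions. Chen, Liu, Mani, and Moitra~\cite{CLMM} need only three spare colours when the girth is large in terms of $\Delta$. For large $\Delta$, $(1+\varepsilon)\Delta$ colours suffice at girth $7$ by Jain, Mizgerd, and Vigoda~\cite{JMV}, and at girth $5$ by Chen and Liu~\cite{CL}. Haqi~\cite{Haqi} needs $\Delta+5$ colours on line graphs. The Main Theorem applies in particular when $q\ge\Delta+\varphi(\Delta)$, so it improves Theorem~\ref{thm:yang}.

The local problem has difficulties of its own. The proofs in~\cite{LO,Yang} give every vertex a number of spare colours proportional to $\Delta$, and their error terms vanish as $\Delta\to\infty$. Under our hypotheses, a vertex of degree $n/2$ may have only neighbours with lists of bounded size. Some of its colours can then be exponentially unlikely, and there is no single large parameter in which to expand.

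\subsection{Proof Ideas}

Fix \emph{fugacities} $\lambda_v>0$. For $U\subseteq V$, the \emph{hard-core model} $\nu_U$ gives each independent set $I\subseteq U$ a probability proportional to $\prod_{v\in I}\lambda_v$. In the \emph{hard-core chain} on $U$, each vertex of $I$ is deleted at rate $1$, and each $v\in U$ with $I\cap N[v]=\varnothing$ is added at rate $\lambda_v$. Its Dirichlet form is
\[
\cD_U(f):=\sum_{v\in U}\lambda_v\,\E_{I\sim\nu_U}\Bigl[\one\{I\cap N[v]=\varnothing\}\,\bigl(f(I+v)-f(I)\bigr)^2\Bigr].
\]

Yang observed that each colour class of a random colouring becomes a hard-core model after suitable conditioning. He bounded its fugacities in the worst case and appealed to the uniqueness threshold, which produces the constant $1+1/e$. We instead control one colour class by comparing it with all the others. Every colour in $L(v)$ is allowed at $v$, while all colour classes together meet $N[v]$ only $\deg(v)+1$ times. The next lemma says that a surplus of this kind forces a spectral gap.

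\begin{keylem}
For every positive integer $M$ there is a $B=B(M)$ with the following property. Let $k_v\ge1$, $\deg(v)\le Mk_v$, and $0<\lambda_v\le1/k_v$ for all $v\in V$. Let $(W_c,J_c)$ be finitely many random pairs of vertex sets such that $J_c$ has law $\nu_{W_c}$ given $W_c$. Suppose that for all $v\in V$,
\begin{equation}\label{eq:surplus}
\sum_c\P(v\in W_c)\le Mk_v\qquad\text{and}\qquad\sum_c\Bigl(\E|J_c\cap N[v]|-\P(v\in W_c)\Bigr)\le-\frac{k_v}2 .
\end{equation}
Then $\Var_{\nu_U}f\le B\,\cD_U(f)$ for every $U\subseteq V$ and every function $f$.
\end{keylem}

To prove it, we swap components of $I\sd J_c$ between $I$ and $J_c$. As in Vigoda's flip dynamics, large components are swapped less often. The new point is to swap all components below a random weight threshold at once, which makes path coupling~\cite{BD} sharp. We then compare with the hard-core chain, using $J_c$ as an encoding in the manner of Jerrum and Sinclair~\cite{JS}.

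Next we treat graphs in which all lists have the same size up to a factor $R$. We use Yang's hidden hard-core models, thinned so that all colours have the same deterministic fugacities, together with his idea of smoothing inside them. We also use the splitting of a Bochner identity by colours from~\cite{Haqi,LO,Yang}. This gives spectral independence~\cite{ALO}, with an error at $v$ proportional to the degree of $v$, and a weighted induction turns that into a spectral gap. The gap we obtain does not depend on $R$.

Finally, we cut the range of list sizes at random into long intervals. Few edges between lists of similar size are cut, and we show that edges between lists of very different sizes have little effect. Since the gap within an interval is independent of its length, both errors can be absorbed.

\subsection{Organisation}

Section~\ref{sec:key} proves the Key Lemma. Section~\ref{sec:balanced} treats lists of comparable sizes, and Section~\ref{sec:main} proves the Main Theorem. Section~\ref{sec:open} discusses what remains open. Apart from textbook facts about reversible chains, the only result we use without proof is that the Glauber dynamics is irreducible when $|L(v)|\ge\deg(v)+2$ for all $v$; see~\cite{source}.

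\section{Proof of the Key Lemma}\label{sec:key}

Fix $U$ and let $s:=4M$. For $X\subseteq V$, put $w(X):=\sum_{v\in X}k_v$ and $k(X):=\max_{v\in X}k_v$. Consider a set $W$ and independent sets $I\subseteq U$ and $J\subseteq W$. A \emph{component} of $(I,J)$ is the vertex set of a component of $G[I\sd J]$. It is \emph{free} if it lies in $U\cap W$. To \emph{swap} a free component $X$ is to replace $(I,J)$ by $(I\sd X,J\sd X)$. The result is again a pair of independent subsets of $U$ and $W$, with the same symmetric difference and the same probability under $\nu_U\times\nu_W$.

Let $h(X):=\max\{0,1-|X|/s\}$ if $X$ is free, and $h(X):=0$ otherwise. Let $r(X):=h(X)/w(X)\in[0,1]$. Given $I$ and an index $c$, sample $(W,J)$ as a fresh copy of $(W_c,J_c)$, sample $\theta$ uniformly from $[0,1]$, and swap all components $X$ with $r(X)>\theta$. Call the new first set $I^c$. For fixed $W$ and $\theta$ this is a measure-preserving involution on pairs. So the chain that jumps from $I$ to $I^c$ at rate $1$, for each $c$, is reversible with respect to $\nu_U$.

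\begin{lem}\label{lem:contract}
For every $f$ we have $\Var_{\nu_U}f\le2\sum_c\E\bigl(f(I)-f(I^c)\bigr)^2$, where $I\sim\nu_U$.
\end{lem}

\begin{proof}
Measure distance by $w(I\sd I')$. Run one jump from independent sets $I$ and $I+v$, using the same $W$, $J$, and $\theta$. We claim that the expected change in distance, over $\theta$, is at most
\begin{equation}\label{eq:change}
|J\cap N[v]|-(1-1/s)\,\one\{v\in W\}.
\end{equation}
If $v\in J$, then $\{v\}$ is a component of $(I,J)$ and all other components are shared. So the distance cannot increase, and the claim holds.

Assume instead that $v\notin J$. Let $X_1,\ldots,X_m$ be the components of $(I,J)$ that meet $N(v)$; note that $m\le|J\cap N[v]|$. In $(I+v,J)$ these merge with $v$ into one component $X$, and $r(X)\le r(X_i)$ for all $i$. If $\theta<r(X)$, then the two new sets are equal. Otherwise they differ on $v$ and on those $X_i$ with $\theta<r(X_i)$. Hence the expected change is
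\[
-r(X)k_v+\sum_i\bigl(r(X_i)-r(X)\bigr)w(X_i)=\sum_ih(X_i)-h(X).
\]
This is always at most $m$. If $v\in W$, then $1-h(X)\le1/s+\sum_i(1-h(X_i))$, so it is at most $m-1+1/s$. This proves \eqref{eq:change}. By \eqref{eq:surplus}, the sum over $c$ of the expected changes is at most $-k_v/2+Mk_v/s=-k_v/4$.

We finish with the standard passage from contraction to spectral gap. Let $f$ be a non-constant eigenfunction of minus the generator, with eigenvalue $\kappa$. Scale $f$ so that $|f(I+v)-f(I)|\le k_v$ always, and $f(I+v)-f(I)=k_v$ for some $I$ and $v$. Then $f$ is $1$-Lipschitz, and at this pair
\[
\kappa k_v=\sum_c\Bigl(k_v-\E\bigl[f((I+v)^c)-f(I^c)\bigr]\Bigr)\ge k_v/4 .
\]
So the gap is at least $1/4$, which is the statement of the lemma.
\end{proof}

For $0\le j\le s$, let
\[
Q_j:=\sum_c\E\sum_{X\text{ free},\ |X|\le j}\frac{\bigl(f(I\sd X)-f(I)\bigr)^2}{k(X)},
\]
where $I\sim\nu_U$ is independent of $(W,J)=(W_c,J_c)$, and $X$ runs over components of $(I,J)$.

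\begin{lem}\label{lem:route}
We have $\Var_{\nu_U}f\le2Q_s$, and $Q_j\le2sM\,\cD_U(f)+2s^2M\,Q_{j-1}$ for $1\le j\le s$.
\end{lem}

\begin{proof}
Condition on $W$ and on the pair $(I,J)$ up to swaps. Each free component is then in one of two states, uniformly and independently. For a function on a discrete cube, the mean square change on flipping a set of coordinates is at most the sum of the mean square changes on flipping each of them; this is immediate from the Fourier expansion. A free component $X$ is swapped with probability $r(X)\le1/k(X)$, and never if $|X|\ge s$. So Lemma~\ref{lem:contract} gives the first statement.

Now consider a term $(I,J,X)$ of $Q_j$. Choose $z\in X$ with $k_z=k(X)$, and let $Y_1,\ldots,Y_m$ be the components of $G[X-z]$. Form $(I_i,J_i)$ from $(I-z,J-z)$ by swapping $Y_1,\ldots,Y_i$. If $z\in I$, we go from $I$ to $I\sd X$ along $I,I_0,\ldots,I_m$. If $z\in J$, we go along $I_0,\ldots,I_m,I_m+z$. There are at most $s$ steps, so $(f(I\sd X)-f(I))^2$ is at most $s$ times the sum of the squared increments.

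Given $W$, the probability of $(I,J)$ is $\lambda_z$ times that of $(I_i,J_i)$. Moreover, $(I_i,J_i)$ and $z$ determine $X$: it consists of $z$ and the components of $(I_i,J_i)$ that meet $N(z)$. As $G[X]$ is connected and bipartite, at most two pairs $(I,J)$ are then possible.

Thus the steps that add or delete $z$ contribute at most $2\cD_U(f)\max_z\sum_c\P(z\in W_c)/k_z\le2M\cD_U(f)$. Every other step swaps a free component $Y$ of some pair, with $|Y|\le j-1$ and $k(Y)\le k(X)$. Given that pair and $Y$, the vertex $z$ is adjacent to some $y\in Y$ with $k_y\le k_z$. So the possible $z$ have total fugacity at most $\sum_{y\in Y}\deg(y)/k_y\le sM$. These steps therefore contribute at most $2sMQ_{j-1}$.
\end{proof}

Since $Q_0=0$, Lemma~\ref{lem:route} proves the Key Lemma.

\section{Lists of Comparable Sizes}\label{sec:balanced}

\begin{defi}
An \emph{$M$-instance} is a graph $G$ with a list-assignment $L$ and real numbers $k_v\ge4$ such that
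\[
\deg(v)+k_v\le|L(v)|\le Mk_v\qquad\text{for all }v .
\]
It is \emph{$R$-balanced} if $k_u\le Rk_v$ for all $u,v$. We write $\rho_v:=\deg(v)/k_v$; note that $\rho_v\le M$.
\end{defi}

Deleting vertices, or conditioning on their colours, leaves an $M$-instance with the same numbers $k_v$. By the AM--GM inequality, for all real $z_v$,
\begin{equation}\label{eq:schur}
2\sum_{uv\in E}\frac{|z_uz_v|}{\sqrt{k_uk_v}}\le\sum_v\rho_vz_v^2 .
\end{equation}

Let $\sigma$ be a uniformly random $L$-colouring; norms and inner products refer to its law. Let $A_v$ be the set of colours in $L(v)$ that are unused on $N(v)$, and let $a_v:=|A_v|$, so $k_v\le a_v\le Mk_v$. Write $\sigma^{v\to c}$ for $\sigma$ with $v$ recoloured $c$. Let $P_v$ be conditional expectation given the colours off $v$, and put
\[
D_v:=1-P_v,\qquad H:=\sum_vD_v,\qquad\cE(f):=\ip f{Hf}=\sum_v\|D_vf\|^2 .
\]
The instance \emph{has gap $\gamma$} if $\Var f\le\cE(f)/\gamma$ for all $f$. In that case $\|Hf\|^2\ge\gamma\cE(f)$ for all $f$.

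For $c\in A_v$ let $f_{v,c}(\sigma):=f(\sigma^{v\to c})-P_vf(\sigma)$, and let $f_{v,c}:=0$ for $c\notin A_v$. This does not depend on $\sigma_v$. We have $\sum_cf_{v,c}=0$ and $\|D_vf\|^2=\E\sum_cf_{v,c}^2/a_v$. Finally, let
\[
\Pi_{v,c}f:=\bigl(\one\{\sigma_v=c\}-1/a_v\bigr)f_{v,c}\qquad\text{and}\qquad\Pi_cf:=\sum_v\Pi_{v,c}f .
\]

\subsection{Pairs of Vertices}

Parts (a) and (b) of the next lemma are variants of inequalities in~\cite{LO,Yang}. We need error terms that remain useful when $k_u$ and $k_v$ are far apart, so we give a proof.

\begin{lem}\label{lem:pair}
There is an absolute constant $C\ge4$ such that the following hold for every $f$ and all distinct $u,v$. Write $y_v:=\|D_vf\|$, $\Sigma_{uv}:=\sum_c\ip{\Pi_{u,c}f}{\Pi_{v,c}f}$, and $\Gamma_{uv}:=\E\sum_c|f_{u,c}f_{v,c}|/(a_ua_v)$.
\begin{enumerate}
\item[\rm(a)] If $uv\notin E$, then $\Sigma_{uv}\le\ip{D_uf}{D_vf}=\|D_uD_vf\|^2$.
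\item[\rm(b)] If $uv\in E$, then $|\Sigma_{uv}|\le\Gamma_{uv}\le y_uy_v/\sqrt{k_uk_v}$ and
\[
\ip{D_uf}{D_vf}\ge\Sigma_{uv}-\frac{C\,\Gamma_{uv}}{\min\{k_u,k_v\}}-\frac{C\,y_uy_v}{k_uk_v}.
\]
\item[\rm(c)] If $uv\in E$, then $\|D_uP_vf\|\le y_u+Cy_v/\sqrt{k_uk_v}$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition on the colours off $\{u,v\}$. Let $X$ and $Y$ be the remaining lists of $u$ and $v$, of sizes $s\ge k_u$ and $t\ge k_v$, and let $Z:=X\cap Y$. We view $f$ as a function of $(a,b)=(\sigma_u,\sigma_v)$.

If $uv\notin E$, then $a$ and $b$ are independent, and $D_u$ and $D_v$ commute. With $g:=D_uD_vf$, the conditional value of $\Sigma_{uv}$ is $\sum_{c\in Z}g(c,c)^2/(st)$, which is at most the mean of $g^2$. This proves (a).

Let $uv\in E$. If $c\in A_u\cap A_v$, then neither $u$ nor $v$ has colour $c$. So $\Sigma_{uv}=\E\sum_cf_{u,c}f_{v,c}/(a_ua_v)$, and the first part of (b) follows from Cauchy--Schwarz.

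The pair $(a,b)$ is uniform on $\Omega:=\{(a,b)\in X\times Y:a\ne b\}$. In the rest of the proof, $|\cdot|$ denotes the unnormalised Euclidean norm of a vector. Write $f=f_0+\alpha(a)+\beta(b)+\zeta(a,b)$, where $f_0$ is constant, $\sum_X\alpha=\sum_Y\beta=0$, and $\zeta$ is orthogonal on $\Omega$ to all functions of $a$ and all functions of $b$. Put $\alpha':=\one_Z\alpha/(s-1)$ and $\beta':=\one_Z\beta/(t-1)$. Then
\[
D_uf=\alpha(a)+\alpha'(b)+\zeta,\qquad D_vf=\beta(b)+\beta'(a)+\zeta .
\]
Let $p:=|D_uf|$ and $q:=|D_vf|$. For each $b$, the sum of $(\alpha(a)+\alpha'(b))^2$ over $a\ne b$ is $|\alpha|^2-\one_Z(b)\alpha(b)^2s/(s-1)$. Hence
\begin{equation}\label{eq:alpha}
p^2\ge|\zeta|^2+(t-2)|\alpha|^2,\qquad\text{and similarly}\qquad q^2\ge|\zeta|^2+(s-2)|\beta|^2 .
\end{equation}
With $w:=\sum_Z\alpha\beta$, expanding the product and using $|Z|\le\sqrt{st}$ gives
\begin{equation}\label{eq:total}
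\sum_\Omega D_uf\,D_vf=|\zeta|^2+w+\frac{(\sum_Z\alpha)(\sum_Z\beta)-w}{(s-1)(t-1)}\ge w-O\Bigl(\frac{pq}{st}\Bigr).
\end{equation}

For $c\in Z$, define
\[
x_c:=\sum_{b\in Y-c}\frac{D_uf(c,b)}{s-\one_Z(b)}=\frac{t-1}s\,\alpha(c)+\frac1{s(s-1)}\sum_{b\in Z-c}\bigl(\alpha(b)+D_uf(c,b)\bigr).
\]
The last term, as a vector indexed by $c\in Z$, has norm $O\bigl((|Z||\alpha|+|Z|^{1/2}p)/s^2\bigr)=O(p/s^{3/2})$. The vector $x$ itself has norm $O(p\sqrt t/s)$. Define $x'$ in the same way with the roles of $u$ and $v$ exchanged. Then
\begin{align*}
\sum_\Omega\sum_c\frac{f_{u,c}f_{v,c}}{a_ua_v}&=\sum_{c\in Z}x_cx'_c-\sum_{b,c\in Z,\ b\ne c}\frac{D_uf(c,b)\,D_vf(b,c)}{(s-1)(t-1)}\\
&=\Bigl(1-\frac1s\Bigr)\Bigl(1-\frac1t\Bigr)w+O\Bigl(\frac{pq}{st}\Bigr).
\end{align*}
Solve this for $w$ and substitute in \eqref{eq:total}. Dividing by $|\Omega|$ and averaging over the conditioning, with Cauchy--Schwarz, proves (b).

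For (c), note that $P_vf=f_0+\alpha(a)-\beta'(a)$. On $\Omega$, the function $D_u\alpha$ has norm at most $p$. The function $\beta'(a)$ has squared norm at most $|\beta|^2/(t-1)=O(q^2/(st))$. Now average over the conditioning.
\end{proof}

From now on we assume that all $k_v\ge C$. Then (b) gives, for every edge $uv$,
\begin{equation}\label{eq:crude}
\ip{D_uf}{D_vf}\ge-2\Gamma_{uv}-\frac{Cy_uy_v}{k_uk_v}\ge-\frac{3y_uy_v}{\sqrt{k_uk_v}} .
\end{equation}

\begin{cor}\label{cor:split}
In an $M$-instance with all $k_v\ge K$, we have $\sum_c\|\Pi_cf\|^2\le\|Hf\|^2+(2CM/K)\,\cE(f)$.
\end{cor}

\begin{proof}
Expand both sides over pairs of vertices. On the diagonal, $\sum_c\|\Pi_{v,c}f\|^2\le y_v^2$. For the other pairs, use Lemma~\ref{lem:pair}(a,b) and \eqref{eq:schur}.
\end{proof}

\subsection{Functions of Single Colour Classes}

Call $F$ \emph{separable} if $F(\sigma)=\sum_cF_c(\sigma^{-1}(c))$, where $F_c$ is a function on the independent subsets of $\{v:c\in L(v)\}$. When $c\in A_v$, write $\partial_vF_c:=F_c(\sigma^{-1}(c)+v)-F_c(\sigma^{-1}(c)-v)$. Let $x_{v,c}:=\max_I|F_c(I+v)-F_c(I)|$, with $x_{v,c}:=0$ if $c\notin L(v)$. We measure $F$ in two ways:
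\[
\cG(F):=\sum_{v,c}\frac{\E\bigl[\one\{c\in A_v\}(\partial_vF_c)^2\bigr]}{k_v}\ \le\ \cL(F):=\sum_{v,c}\frac{x_{v,c}^2}{k_v}.
\]
The next lemma assumes a gap $\gamma$, but its main term does not depend on $\gamma$. This is what lets our induction close.

\begin{lem}\label{lem:separable}
For all $M$ and all $\gamma,\delta>0$ there is a $K$ such that, in every $M$-instance with gap $\gamma$ and all $k_v\ge K$, every separable $F$ satisfies
\[
\Var F\le4B(M)\,\cG(F)+\delta\,\cL(F).
\]
\end{lem}

\begin{proof}
We will choose $t$ large, then $\eta$ small, and then $K$ large, all in terms of $M,\gamma,\delta$. Put
\[
\lambda_v:=\frac1{\E a_v+\eta k_v}\le\frac1{k_v},\qquad\theta_v(\sigma):=\begin{cases}\lambda_v(a_v-1)&\text{if this is at most }1,\\0&\text{otherwise.}\end{cases}
\]
Recolouring one neighbour of $v$ changes $a_v$ by at most $1$, so $\Var a_v\le\deg(v)/\gamma$. Hence, for large $K$,
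\begin{equation}\label{eq:cheb}
\P\bigl(|a_v-\E a_v|>\eta k_v\bigr)\le\frac M{\gamma\eta^2k_v}\qquad\text{and}\qquad\E(1-\theta_v)\le3\eta .
\end{equation}

For each colour $c$ we perform the following experiment. Independently, each vertex $v$ with $\sigma_v=c$ is \emph{hidden} with probability $\theta_v(\sigma)$. A hidden vertex $v$ receives a uniformly random colour from $A_v-c$. Let $I$ be the set of hidden vertices, and let $\tau$ be the resulting colouring. We recover $\sigma$ by recolouring $I$ with $c$. Let
\[
U(\tau):=\{v:\ c\in A_v(\tau),\ \tau_v\ne c,\ \lambda_v(a_v(\tau)-1)\le1\}.
\]
A vertex with $\sigma_v=c$ has no hidden neighbour, so $a_v(\sigma)=a_v(\tau)$ for such a vertex. It follows that the law of $(\tau,I)$ is supported on pairs with $I$ an independent subset of $U(\tau)$, and is proportional to
\begin{equation}\label{eq:joint}
\prod_{v\in I}\lambda_v\prod_{v:\,\tau_v=c}\bigl(1-\theta_v(\tau)\bigr).
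\end{equation}
In particular, $I$ has law $\nu_{U(\tau)}$ given $\tau$.

\begin{claim}\label{clm:gap}
For every $U\subseteq V$, the hard-core chain on $U$ has spectral gap at least $1/B$, where $B=B(M)$.
\end{claim}

\begin{proof}
Run the experiments for all colours from the same $\sigma$, and let $(W_c,J_c)$ be the pair $(U(\tau),I)$ for colour $c$. We check \eqref{eq:surplus}. Its first part holds since $|L(v)|\le Mk_v$.

Let $m$ be the number of vertices of $N[v]$ that are not hidden in the experiment for their own colour. Then $\sum_c|J_c\cap N[v]|=\deg(v)+1-m$. In the experiment for $c$, only the colour $c$ can become newly available at $v$, so $a_v(\tau)\le a_v(\sigma)+1$. Suppose that $a_v(\sigma)\le1/\lambda_v$. Then for $c\in L(v)$ we have $v\in W_c$ unless an unhidden vertex of $N[v]$ has colour $c$. So $v$ lies in at least $|L(v)|-m$ of the sets $W_c$. By \eqref{eq:cheb}, the second sum in \eqref{eq:surplus} is therefore at most
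\[
\deg(v)+1-|L(v)|+|L(v)|\,\P(a_v>1/\lambda_v)\le1-k_v+\frac{M^2}{\gamma\eta^2}\le-\frac{k_v}2 .
\]
Now apply the Key Lemma.
\end{proof}

In the experiment for $c$, let $\Psi_c(\tau,I):=\E\,F_c(\tau^{-1}(c)\cup I_t)$, where $(I_t)$ is the hard-core chain on $U(\tau)$ started at $I$. For fixed $\tau$, the function $I\mapsto F_c(\tau^{-1}(c)\cup I)$ has some Dirichlet form. The expectations of these forms sum over $c$ to at most $\cG(F)$, since $\lambda_v\le1/k_v$. So Claim~\ref{clm:gap} and the spectral theorem give
\begin{equation}\label{eq:smooth}
\sum_c\E(F_c-\Psi_c)^2\le B\,\cG(F)\qquad\text{and}\qquad\sum_c\E\,\cD_{U(\tau)}\bigl(\Psi_c(\tau,\cdot)\bigr)\le e^{-2t/B}\cL(F).
\end{equation}

Let $O_{v,c}$ be the event that $c\in A_v(\sigma)$ and $\sigma_v\ne c$. On this event $I\cap N[v]=\varnothing$ and $a_v(\sigma)=a_v(\tau)$, and we define
\[
\partial_v\Psi_c:=\Psi_c(\tau,I+v)-\Psi_c(\tau,I),\qquad\partial'_v\Psi_c:=\Psi_c(\tau^{v\to c},I)-\Psi_c(\tau,I).
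\]
The first of these is used only when $\theta_v>0$, in which case $v\in U(\tau)$.

\begin{claim}\label{clm:lip}
There are constants $x'_{v,c}$ such that $|\partial'_v\Psi_c|\le x'_{v,c}$ always, and $\sum_{v,c}(x'_{v,c})^2/k_v\le e^{2tM}\cL(F)$.
\end{claim}

\begin{proof}
We have $U(\tau^{v\to c})=U(\tau)\setminus N[v]$. Run the hard-core chains on this set and on $U(\tau)$ from $I$, with the same clocks. For $u\ne v$, let $p_u$ be the probability that they disagree at $u$, as a function of time, and let $p_v:=1$. A disagreement at $u\ne v$ can be created only by an attempt to add $u$, when $u\in N(v)$ or the chains disagree at a neighbour of $u$. Hence $\dot p_u\le k_u^{-1}\sum_{z\in N(u)}p_z$.

Let $A$ be the adjacency matrix of $G$, and let $\mathbf k$ be the diagonal matrix of the $k_v$. Then $p_u(t)\le(e^{t\mathbf k^{-1}A})_{uv}$ for all $u$. Since $|\partial'_v\Psi_c|\le\sum_up_u(t)x_{u,c}$, we may take $x'_{\cdot,c}:=e^{tA\mathbf k^{-1}}x_{\cdot,c}$. The bound follows because $\mathbf k^{-1/2}A\mathbf k^{-1/2}$ has norm at most $M$, by \eqref{eq:schur}.
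\end{proof}

\begin{claim}\label{clm:parts}
For every function $h$ of $\sigma$, we have $\sum_c\E[\Psi_c\,\Pi_ch]\le\bigl(\cE(h)\,(e^{-2t/B}+3\eta e^{2tM})\,\cL(F)\bigr)^{1/2}$.
\end{claim}

\begin{proof}
Consider an outcome $(\tau,I)$ in $O_{v,c}$. By \eqref{eq:joint}, the outcome $(\tau,I+v)$ is $\theta_v/(a_v-1)$ times as likely. The outcome $(\tau^{v\to c},I)$ is $1-\theta_v$ times as likely, and it arises from $a_v-1$ choices of $\tau_v$. Every outcome with $\sigma_v=c$ has one of these two forms, and passing to either leaves $a_v$, $\theta_v$, and $h_{v,c}$ unchanged. Thus
\[
\E[\Psi_c\,\Pi_{v,c}h]=\E\Bigl[\one_{O_{v,c}}\frac{h_{v,c}}{a_v}\bigl(\theta_v\,\partial_v\Psi_c+(1-\theta_v)\,\partial'_v\Psi_c\bigr)\Bigr].
\]
Sum over $v$ and $c$, and use Cauchy--Schwarz together with $\theta_v/a_v\le\lambda_v$. The result is at most
\[
\cE(h)^{1/2}\Bigl(\sum_c\E\,\cD_{U(\tau)}\bigl(\Psi_c(\tau,\cdot)\bigr)+\sum_{v,c}\E(1-\theta_v)\frac{(x'_{v,c})^2}{k_v}\Bigr)^{1/2}.
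\]
We finish by \eqref{eq:cheb}, \eqref{eq:smooth}, and Claim~\ref{clm:lip}.
\end{proof}

Now let $h$ solve $Hh=F-\E F$. Then $\cE(h)\le\Var F/\gamma$. For large $K$, Corollary~\ref{cor:split} gives $\sum_c\|\Pi_ch\|^2\le2\Var F$. The difference $F(\sigma^{v\to c})-\partial_vF_c$ is the same for all $c\in A_v$, so
\[
\Var F=\sum_v\ip{D_vh}F=\sum_{v,c}\E\frac{h_{v,c}\,\partial_vF_c}{a_v}=\sum_c\ip{\Pi_ch}{F_c}+\sum_{v,c}\E\frac{h_{v,c}\,\partial_vF_c}{a_v^2}.
\]
The last sum is at most $K^{-1}(\cE(h)\cL(F))^{1/2}$. In the sum before it, write $F_c=(F_c-\Psi_c)+\Psi_c$, and apply \eqref{eq:smooth} and Claim~\ref{clm:parts}. This gives
\[
(\Var F)^{1/2}\le\bigl(2B\,\cG(F)\bigr)^{1/2}+\gamma^{-1/2}\Bigl(K^{-1}+\bigl(e^{-2t/B}+3\eta e^{2tM}\bigr)^{1/2}\Bigr)\cL(F)^{1/2}.
\]
Choose $t$, $\eta$, and $K$ so that the coefficient of $\cL(F)^{1/2}$ is at most $(\delta/2)^{1/2}$.
\end{proof}

\subsection{The Induction}

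We first turn Lemma~\ref{lem:separable} into a form of spectral independence.

\begin{lem}\label{lem:SI}
For every $M$ there is a $\Lambda=\Lambda(M)$ with the following property. For all $R$ and $\gamma>0$ there is a $K$ such that, in every $R$-balanced $M$-instance with gap $\gamma$ and all $k_v\ge K$, every $g$ satisfies
\[
\sum_v\frac{\Var\E[g\mid\sigma_v]}{1+\Lambda\rho_v}\le\Var g .
\]
\end{lem}

\begin{proof}
Let $F=\sum_vf_v(\sigma_v)$, where each summand has mean zero and norm $n_v$. Set $f_v(c):=0$ for $c\notin L(v)$, and let $N:=\sum_v\rho_vn_v^2$. It suffices to prove that
\begin{equation}\label{eq:linear}
\Var F\le\sum_vn_v^2+\Lambda N .
\end{equation}
Indeed, take $f_v=(\E[g\mid\sigma_v]-\E g)/(1+\Lambda\rho_v)$. Then the sum in the lemma equals $\ip gF$ and is at least $\Var F$, so the lemma follows by Cauchy--Schwarz.

Let $\psi_v:=P_vf_v$, which has mean zero and depends only on the colours of $N(v)$. Let $\Phi:=\sum_v\psi_v$. Then $F=HF+\Phi$, and so
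\[
\Var F=\cE(F)+\ip{HF}\Phi+\Var\Phi .
\]
We have $\cE(F)\le\sum_vn_v^2$. For $u\in N(v)$, Lemma~\ref{lem:pair}(c) gives $\|D_u\psi_v\|\le Cn_v/\sqrt{k_uk_v}$. So \eqref{eq:schur} gives $\ip{HF}\Phi=\sum_v\sum_{u\in N(v)}\ip{D_uf_u}{D_u\psi_v}\le CN$.

To bound $\Var\Phi$, let $\xi_v:=1-a_v/\E a_v$, and write $\Phi=\Phi_0+\Phi_1$ with
\[
\Phi_0:=\sum_c\sum_v\frac{f_v(c)}{\E a_v}\,\one\{c\text{ is unused on }N(v)\},\qquad\Phi_1:=\sum_v\xi_v\psi_v .
\]
The function $\Phi_0$ is separable. Let $Z_{u,v,c}$ be the event that $c$ is unused on $N(v)-u$. By Cauchy--Schwarz, the square of the increment of $\Phi_0$ at $(u,c)$ is at most
\[
\deg(u)\sum_{v\in N(u)}\frac{f_v(c)^2}{k_v^2}\,\one_{Z_{u,v,c}} .
\]
Given all other colours, $\sigma_u=c$ has probability at most $1/k_u$. So for $c\in L(v)$,
\[
\P(Z_{u,v,c})\le2\,\P(c\in A_v)\le2Mk_v\,\P(\sigma_v=c).
\]
Thus $\cG(\Phi_0)\le2M^2N$.

In the rest of the proof, $\lesssim$ hides constants that depend on $M$, $R$, and $\gamma$, and $k:=\min_vk_v$. For $c\in L(v)$, conditioning on one neighbour at a time gives $\P(c\in A_v)\ge\prod_{u\in N(v)}(1-1/k_u)\ge e^{-2MR}$. Hence $\sum_cf_v(c)^2\lesssim kn_v^2$. It follows that $\cL(\Phi_0)\lesssim N$, and that $|\psi_v|\lesssim n_v$ pointwise. By Lemma~\ref{lem:separable}, for large $K$ we have $\Var\Phi_0\le(8BM^2+1)N$.

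For $\Phi_1$, the gap gives $\E\xi_v^2\lesssim1/k$ and $\E\psi_v^2\lesssim n_v^2/k$. Resample the colour of one vertex $u\in N(v)$, and mark the new values with primes. Then
\[
|\xi_v-\xi'_v|\le1/k\qquad\text{and}\qquad|\psi_v-\psi'_v|\lesssim\bigl(|f_v(\sigma_u)|+|f_v(\sigma'_u)|+n_v\bigr)/k .
\]
Given the colours off $u$, the mean of $f_v(\sigma_u)^2$ is $\lesssim n_v^2$, and $\xi_v$ is determined to within $1/k$. Therefore
\[
\|D_u(\xi_v\psi_v)\|^2\le\E\bigl[\xi_v^2(\psi_v-\psi'_v)^2\bigr]+\E\bigl[(\psi'_v)^2(\xi_v-\xi'_v)^2\bigr]\lesssim n_v^2/k^3 .
\]
So $\Var\Phi_1\le\gamma^{-1}\sum_u\deg(u)\sum_{v\in N(u)}\|D_u(\xi_v\psi_v)\|^2\lesssim N/k$, which is at most $N$ for large $K$. This proves \eqref{eq:linear} with $\Lambda:=C+16BM^2+4$.
\end{proof}

The next lemma supplies the gap that Lemma~\ref{lem:SI} assumes.

\begin{lem}\label{lem:onevertex}
Consider an $M$-instance with all $k_u\ge2C^2M$. If deleting some vertex $v$ leaves an instance with gap $\gamma\le1$, then the original instance has gap $\gamma/(7M^2)$.
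\end{lem}

\begin{proof}
Let $g:=P_vf$, so that $\Var f=\|D_vf\|^2+\Var g$. We use primes for the instance $G-v$. The law of $\sigma$ off $v$ has density proportional to $a_v$ with respect to the uniform law on colourings of $G-v$. So the two laws agree within a factor $M$, and $\Var g\le M\Var'g\le M\cE'(g)/\gamma$.

Next, $\cE'(g)\le2M\cE(g)$. Indeed, for $u\notin N[v]$ the conditional variance at $u$ is the same in both instances. For $u\in N(v)$, condition on the colours off $\{u,v\}$. In the notation of \eqref{eq:alpha}, the conditional variance in $G-v$ is $|\alpha|^2/s\le2p^2/|\Omega|$.

Finally, $P_v$ commutes with $D_u$ for $u\notin N[v]$. With Lemma~\ref{lem:pair}(c), this gives
\[
\cE(g)\le2\cE(f)+2C^2\|D_vf\|^2\sum_{u\in N(v)}\frac1{k_uk_v}\le3\cE(f).
\]
Altogether, $\Var f\le(1+6M^2/\gamma)\,\cE(f)$.
\end{proof}

\begin{theorem}\label{thm:balanced}
For every $M$ there is a $\gamma_M\in(0,1]$ with the following property. For every $R$ there is a $K(M,R)$ such that every $R$-balanced $M$-instance with all $k_v\ge K(M,R)$ has gap $\gamma_M$.
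\end{theorem}

\begin{proof}
Let $\Lambda=\Lambda(M)$, $\beta:=2\Lambda(1+\Lambda M)$, and $\gamma_M:=e^{-\beta M}$. Let $K(M,R)\ge\max\{\beta,2C^2M\}$ be large enough for Lemma~\ref{lem:SI} with $\gamma=\gamma_M/(7M^2)$. We prove by induction on $n$ the stronger statement
\begin{equation}\label{eq:weighted}
\Var g\le\sum_ve^{\beta\rho_v}\|D_vg\|^2\qquad\text{for all }g .
\end{equation}
This is trivial if $G$ has no edges, so assume that it has one. By induction and Lemma~\ref{lem:onevertex}, the instance has gap $\gamma_M/(7M^2)$. So Lemma~\ref{lem:SI} applies.

Put $r_v:=1/(1+\Lambda\rho_v)$ and $r:=\sum_vr_v$. Conditioning on $\sigma_u$ lowers $\rho_v$ by $1/k_v$ for each $v\in N(u)$. By Lemma~\ref{lem:SI}, the law of total variance, and induction,
\[
(r-1)\Var g\le\sum_ur_u\,\E\Var(g\mid\sigma_u)\le\sum_ve^{\beta\rho_v}\|D_vg\|^2\Bigl(r-r_v-(1-e^{-\beta/k_v})\sum_{u\in N(v)}r_u\Bigr).
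\]
Since $k_v\ge\beta$ and $r_u\ge1/(1+\Lambda M)$, we have
\[
(1-e^{-\beta/k_v})\sum_{u\in N(v)}r_u\ge\frac{\beta\rho_v}{2(1+\Lambda M)}=\Lambda\rho_v\ge1-r_v .
\]
So each bracket above is at most $r-1$. The same inequality, at a vertex that has a neighbour, shows that $r>1$. Dividing by $r-1$ gives \eqref{eq:weighted}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We may assume that $\gamma_M$ is non-increasing in $M$. For $M\ge1$, define
\[
\kappa_M:=\frac{\gamma_M}{3M+2},\qquad R_M:=\Bigl(\frac{16M}{\kappa_{M+1}}\Bigr)^2,\qquad b_M:=\frac{16(M+1)\log R_{M+1}}{\kappa_{M+2}} .
\]
Then choose $K_1<K_2<\cdots$ such that
\begin{equation}\label{eq:K}
K_M\ge\max\bigl\{K(M,e^{b_M}),\ K(M+1,e^{b_{M+1}}),\ 8Ce^{M/\kappa_{M+1}}\bigr\},\qquad K_{M+1}\ge K_MR_{M+1}e^{b_M}.
\end{equation}
Both parts of the Main Theorem will follow from the next statement.

\begin{theorem}\label{thm:precise}
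Let $k_v:=|L(v)|-\deg(v)>0$, $M_v:=\lceil|L(v)|/k_v\rceil$, and $M^*:=\max_vM_v$. If $k_v\ge K_{M_v}$ for all $v$, then $\Var f\le4\cE(f)/\kappa_{M^*+1}$ for all $f$.
\end{theorem}

\begin{proof}
For $x\ge K_1$, let $m(x)$ be the largest $M\le M^*$ with $K_M\le x$. The \emph{level} of $v$ is $m_v:=m(k_v)$. Note that $|L(v)|\le m_vk_v$. Put $\omega_v:=\kappa_{m_v+1}$. Fix $f$, keep the notation $y_v$ and $\Gamma_{uv}$ of Lemma~\ref{lem:pair}, and let
\[
S_u:=\sum_{z\notin N[u]}\|D_zD_uf\|^2,\qquad T:=\sum_u\omega_u(y_u^2+S_u).
\]
We will show that $\|Hf\|^2\ge T/4$. This gives $\|Hf\|^2\ge\frac14\kappa_{M^*+1}\cE(f)$ for all $f$, so every non-zero eigenvalue of $H$ is at least $\kappa_{M^*+1}/4$. By irreducibility the kernel of $H$ consists of the constants, and the theorem follows.

Let $\psi(x):=\int_{K_1}^x\frac{dz}{z\,b_{m(z)}}$, and let $\theta$ be uniform on $[0,1]$. Partition $V$ into \emph{blocks} according to the value of $\lfloor\psi(k_v)+\theta\rfloor$. An edge is \emph{cut} if its ends lie in different blocks.

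\setcounter{claim}{0}
\begin{claim}\label{clm:blocks}
For every $\theta$, we have $\|Hf\|^2\ge\frac78T-4\sum_{uv\text{ cut}}\Gamma_{uv}$.
\end{claim}

\begin{proof}
Let $V'$ be a block, and let $M$ be the largest level in it. By \eqref{eq:K}, all its vertices have level $M-1$ or $M$. Conditioning on the colours outside $V'$ leaves an $e^{b_M}$-balanced $M$-instance to which Theorem~\ref{thm:balanced} applies. Let $H':=\sum_{v\in V'}D_v$ and $\cE':=\sum_{v\in V'}y_v^2$. Then $\|H'f\|^2\ge\gamma_M\cE'$.

Let $S'$ be the sum of $\|D_zD_uf\|^2$ over ordered pairs of distinct non-adjacent vertices in $V'$. By Lemma~\ref{lem:pair}(a), \eqref{eq:crude}, and \eqref{eq:schur}, we also have $\|H'f\|^2\ge S'-3M\cE'$. Combining the two bounds with weights $1-\kappa_M$ and $\kappa_M$ gives $\|H'f\|^2\ge\kappa_M(\cE'+S')$. Note that $\kappa_M\ge\omega_u$ for all $u\in V'$.

Now sum over the blocks. For pairs in different blocks use Lemma~\ref{lem:pair}(a) and \eqref{eq:crude}. We obtain
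\[
\|Hf\|^2\ge T-\sum_{uv\text{ cut}}\Bigl(4\Gamma_{uv}+\frac{2Cy_uy_v}{k_uk_v}\Bigr).
\]
By \eqref{eq:K}, the second terms sum to at most $C\sum_v\deg(v)y_v^2/k_v^2\le C\sum_vm_vy_v^2/k_v\le T/8$.
\end{proof}

Call an edge $uv$ with $k_u\le k_v$ \emph{long} if $k_v\ge R_{m_v}k_u$, and \emph{short} otherwise.

\begin{claim}\label{clm:short}
The mean over $\theta$ of $4\sum\Gamma_{uv}$, summed over the short edges that are cut, is at most $T/8$.
\end{claim}

\begin{proof}
Let $uv$ be short, with $k_u\le k_v$. By \eqref{eq:K}, $m_v\le m_u+1$. The probability that $uv$ is cut is at most
\[
\psi(k_v)-\psi(k_u)\le\frac{\log R_{m_u+1}}{b_{m_u}}\le\min\Bigl\{\frac{\omega_u}{16m_u},\frac{\omega_v}{16m_v}\Bigr\}.
\]
Now use $4\Gamma_{uv}\le2(y_u^2/k_u+y_v^2/k_v)$ and $\deg(v)\le m_vk_v$.
\end{proof}

\begin{claim}\label{clm:long}
We have $4\sum_{uv\text{ long}}\Gamma_{uv}\le T/2$.
\end{claim}

\begin{proof}
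Write $u\prec v$ if $uv$ is long and $k_u<k_v$. In that case $m_u\le m_v$ and $\omega_u\ge\omega_v$. So
\begin{equation}\label{eq:delta}
\delta_u:=\sum_{v\succ u}\frac1{\omega_vk_v}\le m_uk_u\max_{v\succ u}\frac1{\omega_vR_{m_v}k_u}\le\frac{\omega_u}{256\,m_u}.
\end{equation}
Using $4xy\le x^2/4+16y^2$ for each $v$ and $c$, we get $4\sum_{uv\text{ long}}\Gamma_{uv}\le T/4+16Z$, where
\[
Z:=\sum_v\frac1{\omega_vk_v}\sum_c\E\Bigl[\one\{c\in A_v\}\Bigl(\sum_{u\prec v}\frac{|f_{u,c}|}{a_u}\Bigr)^2\Bigr].
\]
Expand the square into ordered pairs $u,z\prec v$. For any such pair,
\[
\sum_c\E\frac{|f_{u,c}f_{z,c}|}{a_ua_z}\le\frac12\Bigl(\frac{y_u^2}{k_u}+\frac{y_z^2}{k_z}\Bigr).
\]
So the pairs with $z\in N[u]$ contribute at most $\sum_u\delta_u(m_u+1)y_u^2$ to $Z$.

For the other pairs, put $g_{u,c}:=f_{u,c}/\sqrt{a_u}$. By AM--GM and symmetry, they contribute at most
\begin{equation}\label{eq:far}
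\sum_u\sum_{v\succ u}\frac1{\omega_vk_v}\sum_c\ \sum_{z\in N(v)\setminus N[u]}\E\Bigl[\frac{\one\{c\in A_v\cap A_z\}}{a_z}\,g_{u,c}^2\Bigr].
\end{equation}
Fix $u,v,c$, write $g=g_{u,c}$, and use
\[
g(\sigma)^2\le2g(\sigma^{z\to c})^2+2\bigl(g(\sigma)-g(\sigma^{z\to c})\bigr)^2 .
\]
When $c\in A_v\cap A_z$, the vertex $z$ is the only neighbour of $v$ with colour $c$ in $\sigma^{z\to c}$. So this colouring determines $z$, and it arises from fewer than $a_z$ colourings $\sigma$. Hence the first terms, summed over $z$, contribute at most $2\|g\|^2$. The second term contributes at most $4\|D_zg\|^2$ for each $z$.

We have $\sum_c\|g_{u,c}\|^2=y_u^2$. Since $u$ and $z$ are distinct and non-adjacent, also $\sum_c\|D_zg_{u,c}\|^2=\|D_zD_uf\|^2$. So \eqref{eq:far} is at most $\sum_u\delta_u(2y_u^2+4S_u)$. Altogether, by \eqref{eq:delta},
\[
Z\le\sum_u4m_u\delta_u(y_u^2+S_u)\le T/64 .\qedhere
\]
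\end{proof}

Average Claim~\ref{clm:blocks} over $\theta$, and apply Claims~\ref{clm:short} and~\ref{clm:long}. This gives $\|Hf\|^2\ge(\frac78-\frac18-\frac12)T=T/4$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The transition operator of the Glauber dynamics is $1-\frac1n\sum_v\frac{a_v}{|L(v)|}D_v$, and $a_v/|L(v)|\ge1/M^*$. So whenever Theorem~\ref{thm:precise} applies, the relaxation time is at most $4nM^*/\kappa_{M^*+1}$.

For part 2, let $M:=\lceil1+1/\varepsilon\rceil$ and $K^*_\varepsilon:=K_M$. Then $M_v\le M$ and $k_v\ge K_M$ for all $v$, so the relaxation time is $O_\varepsilon(n)$.

For part 1, let
\[
\varphi(d):=\min_{M\ge2}\max\{K_M,\ d/(M-1)\}.
\]
This function is non-decreasing and is $o(d)$. If $k_v\ge\varphi(\deg(v))$, then for some $M$ we have both $k_v\ge K_M$ and $M_v\le M$. So Theorem~\ref{thm:precise} applies. If $M^*\le2$, the relaxation time is $O(n)$. Otherwise, a vertex with $M_v=M^*$ has $\deg(v)>(M^*-2)k_v\ge K_{M^*}$. Then \eqref{eq:K} gives $M^*/\kappa_{M^*+1}\le\log\Delta$, and the relaxation time is at most $4n\log\Delta$.
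\end{proof}

\section{Sharpness and Open Questions}\label{sec:open}

The leading term in the Main Theorem cannot be lowered: a clique whose lists are identical and of size $\deg(v)+1$ admits no recolouring at all. The order $n$ in part 2 is also optimal, since a given vertex is chosen only once in $n$ steps on average. What remains of Conjecture~\ref{conj:local} is the size of the error term.

Our $\varphi$ is weak because we lose an exponential in the Key Lemma, and further exponentials in Sections~\ref{sec:balanced} and~\ref{sec:main}. In the Key Lemma, the contraction of Lemma~\ref{lem:contract} loses only a constant factor. The large loss comes from Lemma~\ref{lem:route}, where a component is taken apart one vertex at a time. This suggests the following questions.

\begin{question}
Does the Key Lemma hold with $B(M)$ polynomial in $M$?
\end{question}

\begin{question}
Does the Main Theorem hold with $\varphi(d)=O(d^{1-c})$ for some $c>0$, or with $\varphi$ bounded?
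\end{question}

Finally, our proof uses the colours themselves and not just the list sizes. Swapping a component requires that all colour classes be independent sets of one and the same graph. The argument therefore does not carry over to correspondence colouring.

\end{document}
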